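\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[linktocpage]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathscr D}
\newcommand{\II}{\mathbb I}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\mm}{\mathfrak m}
\newcommand{\NX}{\widetilde X}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

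\begin{document}
\title{Differential Operators and Idealizers of Normal Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ring $\DD(X)$ of differential operators on a variety $X$ is noetherian and finitely generated when $X$ is a curve, but has neither property when $X$ is the cubic cone. We determine the normal complex affine surfaces for which each property holds. The ring is noetherian, on either side, exactly when the tangent sheaf of every singularity becomes free on a finite cover that is \'etale away from the singular point. For finite generation exactly two further kinds of singularity are allowed, up to such covers: cusps, and contractions of the diagonal in the square of a curve. We also show that the idealizer of a normal surface in a Weyl algebra is right noetherian only if the surface is smooth.
\end{abstract}

\maketitle
\tableofcontents

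\section{Introduction}

We work over $\CC$. A curve or surface called $X$ is irreducible and affine, its coordinate ring is $\OO(X)$, and its ring of differential operators is $\DD(X)$. If $I$ is the ideal of $X\subseteq\mathbb A^n$, then $\DD(X)\cong\II_{A_n}(IA_n)/IA_n$, where
$$\II_{A_n}(IA_n)=\{P\in A_n\mid PI\subseteq IA_n\}$$
is the idealizer of $IA_n$ in the Weyl algebra $A_n$ \cite[Proposition 1.6]{SMST}. This paper concerns the finiteness properties of these two rings when $X$ is a surface.

Malgrange asked whether the differential operators on a singular space form a finitely generated algebra (see \cite{Vig73}). In dimension one they do.

\begin{theorem}[\cite{SMST,Muh}]
If $X$ is a curve, then $\DD(X)$ is finitely generated and is left and right noetherian.
\end{theorem}

In dimension two they need not.

\begin{theorem}[\cite{BGG}]
If $X=\mathbb V(x^3+y^3+z^3)$, then $\DD(X)$ is not finitely generated and is neither left nor right noetherian.
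\end{theorem}

Vigu\'e \cite{Vig74} showed that finite generation also fails for other normal cones over curves of positive genus, whereas quotient singularities have both finiteness properties \cite{Kantor}. These results rest on a grading or on a smooth finite cover, and a general singularity has neither.

\begin{question}\label{Q}
For which normal surfaces $X$ is $\DD(X)$ noetherian, and for which is it finitely generated?
\end{question}

We answer both parts of Question \ref{Q}. A \emph{cover} of a normal analytic surface germ $(X,x)$ will mean a finite surjection $(X',x')\to(X,x)$ of normal germs which is \'etale away from $x'$.

\begin{definition}
A normal surface germ is
\begin{enumerate}
\item[(a)] \emph{quasi-free} if it has a cover with free tangent sheaf;
\item[(b)] \emph{of cusp type} if it has a cover which is a cusp, that is, which is resolved by a cycle of rational curves;
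\item[(c)] \emph{of diagonal type} if it has a cover in common with the germ $X_C$ obtained by contracting the diagonal of $C\times C$, for some smooth projective curve $C$ of genus at least two.
\end{enumerate}
\end{definition}

\begin{theorem}\label{noeth}
For a normal surface $X$ the following are equivalent:
\begin{enumerate}
\item $\DD(X)$ is right noetherian;
\item $\DD(X)$ is left noetherian;
\item $\gr\DD(X)$, taken for the order filtration, is finitely generated;
\item every singularity of $X$ is quasi-free.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{fg}
Let $X$ be a normal surface. Then $\DD(X)$ is a finitely generated $\CC$-algebra if and only if every singularity of $X$ is quasi-free, of cusp type or of diagonal type. Singularities of the last two types are never quasi-free.
\end{theorem}

For example, the differential operators on $\mathbb V(x^4+y^4+z^4+xyz)$ form a finitely generated algebra which is noetherian on neither side. We know of no earlier normal variety with this behaviour. Normality cannot be dropped from Theorem \ref{noeth}: without it $\DD(X)$ can be noetherian on one side only, and can be noetherian when $\gr\DD(X)$ is not \cite{SMST}.

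Quotient singularities are quasi-free. The converse is equivalent to the Zariski--Lipman conjecture for normal surfaces, which says that a germ with free tangent sheaf is smooth. A counterexample to that conjecture has been announced in \cite{OAI}. We do not use it, but it would show that `quasi-free' cannot be replaced by `quotient' in general. The replacement can be made in the following cases.

\begin{corollary}\label{lc}
Let $X$ be a normal surface, each of whose singularities is quasi-homogeneous or log canonical. Then $\DD(X)$ is noetherian if and only if $X$ has only quotient singularities. It is finitely generated if and only if $X$ has only quotient singularities and singularities of cusp type.
\end{corollary}

We now turn to idealizers. McCaffrey \cite{McC} proved that $\II_{A_n}(IA_n)$ is right noetherian when $X$ is smooth, and Reynolds \cite{Rey} proved that it is noetherian for plane curves with injective normalisation map. For normal surfaces we prove the converse of McCaffrey's theorem.

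\begin{theorem}\label{ideal}
Let $X\subsetneq\mathbb A^n$ be a surface with ideal $I$. If $\II_{A_n}(IA_n)$ is right noetherian, then the normalisation of $X$ is smooth. In particular, if $f\in\CC[x,y,z]$ defines a normal surface, then $\II_{A_3}(fA_3)$ is noetherian on either side if and only if that surface is smooth.
\end{theorem}

To prove Theorems \ref{noeth} and \ref{fg}, we extend the tangent bundle of a punctured non-quotient germ to a bundle $\Lambda$ on an orbifold resolution, so that $\Lambda$ is semistable of degree zero on each exceptional curve. This bundle is closed under the Lie bracket, and the differential operators on the germ are the sections of its enveloping algebra. We then restrict operators to the exceptional divisor. If the restrictions have few symbols, we find a factor ring which is not noetherian. Otherwise the symbols force $\Lambda$ to be trivial on a cover. In the first case finite generation is still possible, but only if commutators with some operator can raise the order. This leads to the cusp and diagonal types, where the operator is the Laplacian of a holomorphic metric.

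Several steps adapt earlier ideas. The construction of $\Lambda$ is a form of Langton's method \cite{Langton}, which Chen and Sun \cite{CS} applied across a negative divisor. The quantity we maximise is closely related to the local Chern classes of Wahl and Langer \cite{Wahl,Langer}. For cones, the relation between differential operators and positivity of the tangent bundle appears in \cite{BGG,Vig74,Mallory}.

\section{Preliminaries}

This section fixes our language and records some standard facts in the form that we need.

\subsection{Rings of Differential Operators of Surfaces}

Let $(X,x)$ be a normal surface germ, with analytic local ring $(R,\mm)$ and punctured germ $U$. Write $D=\bigcup_m D^m$ for its ring of differential operators, filtered by order, and put $\widehat D=\widehat R\otimes_RD$. The $R$-module $D^m$ is finitely generated and reflexive of rank $\binom{m+2}2$, and consists of all holomorphic operators of order at most $m$ on $U$. Hence operators lift uniquely to covers, and $D=(D')^G$ for a Galois cover with group $G$ and ring of operators $D'$. The formation of $D^m$ commutes with localisation, analytification and completion.

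\begin{lemma}\label{local}
Let $X$ be a normal surface.
\begin{enumerate}
\item $\DD(X)$ is finitely generated if and only if, at every singular point, the ring $D$ is generated by some $D^m$. The same holds with $\widehat D$ in place of $D$.
\item If $\gr D$ is a finitely generated $R$-algebra at every singular point, then $\gr\DD(X)$ is finitely generated.
\item If an ideal $J$ of $D$ contains a power of $\mm$, then $\DD(X)\to D/J$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
An inclusion $\DD^l(X)\subseteq\DD^m(X)^k$ of finitely generated $\OO(X)$-modules can be tested on analytic or complete local rings, by faithful flatness. It holds at all smooth points when $m\geq1$ and $k\geq l$, and there are finitely many singular points. This proves (1), and (2) is proved in the same way. For (3), use $D=R\,\DD(X)$ and $R=\OO(X)+\mm^k$.
\end{proof}

\subsection{Orbifold Models}

A \emph{model} of $(X,x)$ is a smooth orbifold surface $Y$, proper over $X$ and isomorphic to it over $U$, whose reduced exceptional fibre $E=\sum E_i$ is a normal crossing divisor with smooth components. We treat $Y$ as a germ along $E$. Bundles, degrees and intersection numbers are taken in the orbifold sense. The curve $E$ is connected, and the matrix $(E_i\cdot E_j)$ is negative definite.

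Coherent cohomology on $Y$ is that of the invariant direct image on the coarse space, so the theorem on formal functions applies. In particular, a section of a bundle over $E$ which extends to $kE$ for every $k$ extends to $Y$.

Put $K=K_Y$ and $\Theta=T_Y(-\log E)$. Let $\VV=\bigcup\VV^m$ be the sheaf of logarithmic differential operators, generated by $\OO_Y$ and $\Theta$. If $t$ is a local equation of $E_i$, then $t\partial_t$ defines a canonical section $\theta_i$ of $\Theta|_{E_i}$, and there is an exact sequence
\begin{equation}\label{atiyah}
0\to\OO_{E_i}\theta_i\to\Theta|_{E_i}\to T_{E_i}(-\log(E-E_i))\to0.
\end{equation}
The last term has degree $-(K+E)\cdot E_i$. When $E$ is irreducible we write $\theta$ for $\theta_i$. We call the model \emph{nef} if $(K+E)\cdot E_i\geq0$ for all $i$.

We use two operations on models. The root stack $Y_N\to Y$ adjoins an $N$th root of the local equation of each $E_i$. A connected finite \'etale cover of $E$ extends to one of $Y$, and this is a model of a cover of $(X,x)$. Under both operations $\Theta$ pulls back to $\Theta$, so nef models remain nef.

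\begin{lemma}\label{model}
Suppose that $(X,x)$ is neither smooth nor a quotient singularity. Then it has a nef model with only finitely many orbifold points. These are smooth points of $E$, and their stabilisers act faithfully on $E$.
\end{lemma}

\begin{proof}
Take the minimal resolution with simple normal crossings. Its exceptional divisor is not a chain of rational curves. Contract its maximal rational twigs, that is, the maximal chains of rational curves which begin at a free end and contain no branching component. Each twig becomes a cyclic quotient point $\CC^2/\mu_m$, at which the remaining divisor is the image of a coordinate axis. Regard these as orbifold points.

If $E_i$ has genus $g_i$, contains $n_i$ nodes of $E$, and has orbifold points of orders $m_{ij}$, then
\begin{equation}\label{degree}
(K+E)\cdot E_i=2g_i-2+n_i+\sum_j(1-1/m_{ij}).
\end{equation}
Suppose that this is negative, so $g_i=0$ and $n_i\leq1$. If $n_i=1$, there is at most one orbifold point, and $E_i$ would itself have belonged to a twig. If $n_i=0$, the resolution graph is a chain, or a star with three arms and $\sum_j1/m_{ij}>1$. Such graphs give quotient singularities \cite{Bri}.
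\end{proof}

\subsection{Nef Bundles}

A vector bundle on $Y$ or $E$ is \emph{nef} if every quotient bundle of its restriction to each $E_i$ has nonnegative degree. We call it \emph{flat} if both it and its dual are nef. This is a numerical condition: it says that the bundle is semistable of degree zero on each $E_i$. Nefness is preserved by quotients, extensions, tensor products and the two operations above. For curves see \cite[Chapter 6]{Laz}; the orbifold case follows by passing to a smooth curve finite over $E_i$.

\begin{lemma}\label{max}
Let $\FF$ be a bundle on $Y$ whose dual is nef.
\begin{enumerate}
\item A section of $\FF|_E$ vanishes either everywhere or nowhere.
\item Every section of $\FF$ over $U$ extends to $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero section over $E_i$ with a zero would span a line subbundle of positive degree. As $E$ is connected, (1) follows.

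The sections over $U$ form the reflexive hull of $H^0(Y,\FF)$, so they are meromorphic along $E$. Let $Z\geq0$ be the polar divisor of one of them. For each $E_i\leq Z$ we obtain a nonzero map $\OO(-Z)|_{E_i}\to\FF|_{E_i}$, whence $Z\cdot E_i\geq0$. Thus $Z^2\geq0$, and $Z=0$.
\end{proof}

Fix an effective divisor $H$ supported on $E$ such that $-H-K$ and $-H-K-E$ have positive degree on every $E_i$, and $\OO(-H)$ is generated by two functions $g_1,g_2\in\mm$. Since $\dim E=1$, it suffices to take for $-H$ a large multiple of a relatively ample exceptional Cartier divisor on the coarse space. Fix also an integer $\nu$ with $\nu E\geq3H$.

\begin{lemma}\label{van}
\begin{enumerate}
\item If $\FF(-K)$ is nef, then $H^1(Y,\FF)=0$.
\item If $\FF$ is flat, then $H^0(Y,\FF(-\nu E))\subseteq\mm H^0(Y,\FF)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use the usual induction on cycles, as in \cite{Lau72}, to show that $H^1(\FF|_Z)=0$ for all $Z>0$ supported on $E$. Choose $E_i\leq Z$ with $Z\cdot E_i<0$. The kernel of $\FF|_Z\to\FF|_{Z-E_i}$ is $\FF(E_i-Z)|_{E_i}$, and its first cohomology is dual to $H^0(\FF^*(K+Z)|_{E_i})=0$. Now apply the theorem on formal functions.

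(2) The functions $g_1,g_2$ give an exact Koszul sequence
$$0\to\FF(-H)\to\FF(-2H)^{\oplus2}\to\FF(-3H)\to0.$$
By (1), $H^0(\FF(-3H))=(g_1,g_2)H^0(\FF(-2H))$.
\end{proof}

It will be important that $\nu$ does not depend on $\FF$.

\section{A Flat Extension of the Tangent Bundle}

By a \emph{flat extension} we mean a flat bundle $\Lambda$ on a model, together with an identification $\Lambda|_U=T_U$. We first construct one, and then use it to describe $D$.

\subsection{Existence}

\begin{proposition}\label{flat}
Let $Y$ be the model of Lemma \ref{model}. Then some root stack $Y_N$ carries a flat extension.
\end{proposition}

\begin{proof}
In this proof only, replace $Y$ by a smooth projective orbifold containing it. A \emph{lattice} is an algebraic vector bundle on some $Y_N$, identified with $\Theta$ away from $E$. We do not distinguish a lattice from its pullbacks to further root stacks. Reflexive sheaves on $Y_N$ are locally free, so a lattice may be prescribed arbitrarily at the generic points of $E$, and is determined by these data. We shall maximise the rational number $\ch_2(\Lambda)$.

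Let $F$ be an exceptional component of $Y_N$, and let $M$ be a subbundle of $\Lambda|_F$ of rank $r$. The inverse image $\Lambda^+$ of $M(F)$ in $\Lambda(F)$ is a lattice. If instead $M$ is a quotient bundle, then $\Lambda^-=\ker(\Lambda\to M)$ is a lattice. Riemann--Roch for the inclusion of $F$ gives
\begin{equation}\label{hecke}
\ch_2(\Lambda^\pm)-\ch_2(\Lambda)=\pm\deg M+\tfrac r2F^2.
\end{equation}
If we first pull back to $Y_{Nk}$, the right side becomes $\pm\deg M/k+rF^2/2k^2$. Taking $k$ large, we see that a lattice with maximal $\ch_2$ is flat. It remains to prove that such a lattice exists.

We first show that $\ch_2$ is bounded above. Saturating a fixed rational vector field in $\Lambda$ gives an exact sequence
$$0\to M(Z)\to\Lambda\to M'(Z')\otimes\mathcal I\to0.$$
Here $M,M'$ are fixed line bundles, $Z,Z'$ are $\mathbb Q$-divisors supported on $E$, and $\mathcal I$ is an ideal of finite colength. Hence $2\ch_2(\Lambda)\leq(M+Z)^2+(M'+Z')^2$, which is bounded above by negative definiteness.

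We next show that one root stack suffices. Let $t_i$ be a uniformiser at the generic point of $E_i\subset Y$. Choosing a basis of eigenvectors for $\mu_N$, we may write any lattice at that point as
$$\langle t_i^{-a_i}e_i,\ t_i^{-b_i}e_i'\rangle,\qquad0\leq b_i\leq a_i\leq1,$$
with $e_i,e_i'$ rational vector fields on $Y$. Keep these vector fields fixed, and let $(a,b)$ vary over the rational points of the polytope $\Pi$ defined by the displayed inequalities. This gives lattices $\Lambda(a,b)$. The bundle $\Lambda_0=\Lambda(0,0)$ is defined on $Y$, and $e_i$ spans a line subbundle $M_i\subset\Lambda_0|_{E_i}$, with quotient $M_i'$ say. We have the usual formula for a parabolic Chern character:
\begin{multline}\label{quad}
\ch_2\Lambda(a,b)=\ch_2\Lambda_0+\sum_i(a_i\deg M_i+b_i\deg M_i')\\
+\tfrac12\sum_i(a_i^2+b_i^2)E_i^2+\sum_pq_p.
\end{multline}
The last sum is over the nodes $p\in E_i\cap E_j$, with $q_p=a_ia_j+b_ib_j$ if $M_i(p)=M_j(p)$, and $q_p=a_ib_j+b_ia_j$ otherwise. Indeed, in a local frame of $\Lambda_0$ adapted to the $M_i$, each $\Lambda(a,b)$ is spanned by monomial multiples of the frame vectors. One now applies \eqref{hecke} repeatedly, one component at a time. Raising the weights along $E_i$ adds $a_i$ or $b_i$ to $\deg M_j$ for each node $p\in E_i\cap E_j$, according as $M_i(p)=M_j(p)$ or not, and adds the other number to $\deg M_j'$.

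The quadratic part of \eqref{quad} is one of finitely many forms, and the other coefficients have denominators bounded in terms of $Y$. Among the real points of $\Pi$ at which \eqref{quad} is maximal, choose one lying in a face of least dimension. The quadratic part is nondegenerate along that face, since otherwise we could move to a smaller face without changing the value. So our point is the unique critical point on the affine span of the face. By Cramer's rule its coordinates lie in $\frac1N\mathbb Z$, for an integer $N$ depending only on $Y$.

Thus the supremum of $\ch_2$ may be computed on this one $Y_N$. There its values have bounded denominators and are bounded above, so the supremum is attained.
\end{proof}

\subsection{Reduction to an Enveloping Algebra}

\begin{proposition}\label{env}
Let $\Lambda$ be a flat extension on a nef model $Y$. Then $\Lambda\subseteq\Theta$ and $[\Lambda,\Lambda]\subseteq\Lambda$. Let $\UU\subseteq\VV$ be the sheaf of rings generated by $\OO_Y$ and $\Lambda$, with its order filtration. Then $\gr\UU=\Sym\Lambda$, each left $\OO_Y$-module $\UU^m$ is a flat bundle, and
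$$D^m=H^0(Y,\UU^m).$$
\end{proposition}

\begin{proof}
The bundle $\Theta^*$ is nef by \eqref{atiyah}. By Lemma \ref{max}, the identity of $T_U$ extends to a section of $\Lambda^*\otimes\Theta$. Thus $\Lambda\subseteq\Theta$.

Let $Z\geq0$ be the least divisor such that $[\Lambda,\Lambda]\subseteq\Lambda(Z)$. Since $\Lambda$ preserves $\OO_Y$, the bracket is $\OO_Y$-bilinear modulo $\Lambda$. For each $E_i\leq Z$ it therefore induces a nonzero linear map $\bigwedge^2\Lambda|_{E_i}\to\Lambda(Z)|_{E_i}$. Hence $Z\cdot E_i\geq0$ for these $i$, and so $Z=0$.

It follows that the ordered monomials in a local frame of $\Lambda$ span $\UU$. They are independent, because they are so over $U$. Thus $\gr\UU=\Sym\Lambda$, and $\UU^m$ is an iterated extension of flat bundles. The last assertion now follows from Lemma \ref{max}.
\end{proof}

\section{When \texorpdfstring{$\DD(X)$}{D(X)} is Noetherian}

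In this section we prove Theorem \ref{noeth}. There are two cases, depending on how many operators survive restriction to $E$.

\begin{notation}\label{NOT}
Let $(X,x)$ be a singularity which is not a quotient singularity. Let $Y$ be a root stack as in Proposition \ref{flat}, with $\Lambda$ and $\UU$ as above. Logarithmic vector fields preserve $\OO(-kE)$, so
$$J_k=H^0(Y,\UU(-kE))$$
is a two-sided ideal of $D=J_0$. We have $J_kJ_l\subseteq J_{k+l}$ and $\mm^k\subseteq J_k$.

Give $N_k=J_k/J_{k+1}\subseteq H^0(\UU(-kE)|_E)$ the filtration induced by the order filtration of $\UU(-kE)|_E$. Put $\overline D=N_0$ and
$$\Sigma=\gr\overline D\subseteq H^0(\Sym\Lambda|_E).$$
We say that $D$ is \emph{thin} if $\dim\Sigma_m\leq1$ for all $m$, and \emph{thick} otherwise.
\end{notation}

By Lemma \ref{max}, a nonzero homogeneous element of $\Sigma$ vanishes nowhere. In particular, evaluation at a point embeds $\Sigma$ in a polynomial ring in two variables.

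\subsection{The Thin Case}

\begin{proposition}\label{thin}
If $D$ is thin, then $D/J_\nu$ is neither left nor right noetherian.
\end{proposition}

\begin{proof}
Lemma \ref{van}, applied to $\UU^m$, gives $D^m\cap J_\nu\subseteq\mm D^m$. Hence
$$\sum_{k<\nu}\dim N_k^m\geq\dim D^m/(D^m\cap J_\nu)\geq\dim D^m/\mm D^m\geq\binom{m+2}2.$$
So for some $k<\nu$ the dimensions of the spaces $\gr^mN_k$ are unbounded.

Take $P_1,\dots,P_r\in N_k$ of the same order, with linearly independent symbols $\sigma_1,\dots,\sigma_r$. We claim that the sum $\sum P_i\overline D$ is direct. Suppose that $\sum P_iQ_i=0$ with the $Q_i\in\overline D$ not all zero, and let $l$ be their greatest order. As $D$ is thin, their symbols of degree $l$ are $c_i\tau$, where $0\neq\tau\in\Sigma_l$ and the scalars $c_i$ are not all zero. Then $(\sum c_i\sigma_i)\tau=0$. This is impossible, because $\tau$ vanishes nowhere.

Since $r$ can be arbitrarily large, the right $D/J_\nu$-module $N_k$ has infinite uniform dimension. It is therefore a subquotient of $D/J_\nu$ which is not noetherian. The same argument applies on the left.
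\end{proof}

\subsection{The Thick Case}

\begin{proposition}\label{thick}
If $D$ is thick, then $(X,x)$ is quasi-free.
\end{proposition}

\begin{proof}
Choose linearly independent $\sigma_1,\sigma_2\in\Sigma_m$. At each point of $E$ these are non-proportional binary forms of the same degree, so they are algebraically independent.

We first trivialise $\Lambda|_E$. At each $p\in E$, the pair $(\sigma_1,\sigma_2)$ determines a $\mathrm{GL}_2$-orbit in $W=(\Sym^m\CC^2)^{\oplus2}$. An orbit closure in $W$ is the zero set of an equivariant polynomial map $W\to V$, for some representation $V$. Applying this map to $(\sigma_1,\sigma_2)$ gives a section of the bundle associated to $\Lambda|_E$ and $V$. That bundle is flat, so the section vanishes everywhere or nowhere. Hence the orbit does not depend on $p$.

Fix a point $w$ of this orbit. Its stabiliser is finite, since it fixes two algebraically independent polynomials in two variables. As $E$ is reduced, the frames of $\Lambda|_E$ in which $(\sigma_1,\sigma_2)$ equals $w$ form a finite \'etale cover of $E$. Pass to the cover of $Y$ given by one of its connected components. Operators lift to this cover, so we may assume that $\Lambda|_E$ has a frame.

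We show by induction that this frame extends to $kE$ for every $k$. Suppose that $\xi=(\xi_1,\xi_2)$ extends it to $kE$. Lift $\xi$ to frames $\xi^a$ on $(k+1)E$, over the members of a Stein cover. Then
$$\xi_i^a-\xi_i^b=\sum_jn_{ij}^{ab}\xi_j,$$
where the $n_{ij}$ are cocycles in $\OO(-kE)|_E\subseteq\OO_{(k+1)E}$.

Let $\sigma\in\{\sigma_1,\sigma_2\}$ be the symbol of the image in $\overline D$ of $P\in D$. The order of $P$ itself may exceed $m$. Modulo $\UU(-(k+1)E)$, expand $P=\sum_\mu c_\mu^a(\xi^a)^\mu$ in ordered monomials. The functions $c_\mu^a$ glue on $kE$, so they restrict to constants $c_\mu$ on $E$. We have $c_\mu=0$ for $|\mu|>m$, and $\sigma=\sum_{|\mu|=m}c_\mu\xi^\mu$. Subtracting two expansions gives
$$\sum_\mu(c_\mu^b-c_\mu^a)\xi^\mu=\sum_\mu c_\mu\big((\xi^a)^\mu-(\xi^b)^\mu\big)\quad\text{in }\UU(-kE)|_E.$$
The right side has order at most $m$, and its symbol of degree $m$ is $\sum n_{ij}^{ab}\xi_j\,\partial\sigma/\partial\xi_i$. The coefficients on the left are coboundaries in $\OO_{(k+1)E}$. Therefore
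$$\sum_{i,j}[n_{ij}]\otimes\xi_j\frac{\partial\sigma}{\partial\xi_i}=0\quad\text{in }H^1(\OO_{(k+1)E})\otimes_\CC\CC[\xi_1,\xi_2].$$
The Jacobian of $\sigma_1,\sigma_2$ is nonzero, so every class $[n_{ij}]$ vanishes.

Write $n^{ab}=h^a-h^b$ with matrices $h^a$ over $\OO_{(k+1)E}$. On $E$ the $h^a$ glue to a constant matrix, and by subtracting it we may assume that they vanish there. The frames $(1-h^a)\xi^a$ now glue on $(k+1)E$, which completes the induction.

By the theorem on formal functions the frame extends to $Y$. Thus $T_U$ is trivial on our cover, and the reflexive tangent sheaf of the cover is free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noeth}]
Suppose that $(X,x)$ is quasi-free. Freeness of the tangent sheaf passes to further covers, so there is a Galois cover with free tangent sheaf, say with group $G$. Then $\gr D'$ is a polynomial ring $R'[\xi_1,\xi_2]$, and $\gr D=(\gr D')^G$ is finitely generated over $R$ by Noether's theorem. By Lemma \ref{local}, (4) implies (3). Clearly (3) implies (1) and (2).

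If some singularity is not quasi-free, then its ring $D$ is thin by Proposition \ref{thick}. By Proposition \ref{thin} and Lemma \ref{local}(3), $\DD(X)$ has a factor ring which is noetherian on neither side. So each of (1) and (2) implies (4).
\end{proof}

\section{When \texorpdfstring{$\DD(X)$}{D(X)} is Finitely Generated}

We prove the necessity of the condition in Theorem \ref{fg} in the first two subsections, and its sufficiency in the third.

\subsection{Reduction to an Irreducible Exceptional Curve}

Keep Notation \ref{NOT}. In this subsection and the next, we assume that $(X,x)$ is not quasi-free and that $D$ is generated by some $D^m$. Then $D$ is thin, and
$$B=D/J_\nu$$
is a finitely generated $\CC$-algebra which is not noetherian.

\begin{lemma}\label{noder}
Every derivation of $R$ lies in $J_1$. In particular, every global section of $\Theta$ vanishes in $\Theta|_E$.
\end{lemma}

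\begin{proof}
Suppose that a derivation $\xi$ is not in $J_1$. The powers of its symbol span $\Sigma$, so $\overline D=\CC[\xi]$. Hence, for large $m$, the algebra $B$ is generated by $\xi$ and the image $V$ of $J_1\cap D^m$. The space $V$ is finite dimensional, $[\xi,V]\subseteq V$ and $V^\nu=0$. Thus $B=\sum_{k<\nu}V^k\CC[\xi]$ is a finite module over $\CC[\xi]$, and so is noetherian. This is a contradiction.
\end{proof}

\begin{lemma}\label{anchor}
The map $\rho\colon\Lambda|_E\to\Theta|_E$ vanishes nowhere.
\end{lemma}

\begin{proof}
Otherwise $\Lambda\subseteq\Theta(-E)$, by Lemma \ref{max}. At a general point of a component $\{t=0\}$ of $E$, choose a frame $e_1,e_2$ of $\Theta$ such that $\Lambda=\langle t^ae_1,t^be_2\rangle$, where $1\leq a\leq b$. Then $[t^ae_1,t^be_2]\in t^{a+b}\Theta\subseteq t\Lambda$. So $[\Lambda,\Lambda]\subseteq\Lambda(-E)$. Also $\Lambda$ maps $\OO(-kE)$ into $\OO(-(k+1)E)$. It follows that $[J_k,J_l]\subseteq J_{k+l+1}$ for all $k,l\geq0$.

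A finite generating set of $B$ therefore generates a nilpotent, and hence finite dimensional, Lie algebra. Then $B$ is a factor of its enveloping algebra and is noetherian, a contradiction.
\end{proof}

\begin{lemma}\label{cusp}
If $(K+E)\cdot E_i=0$ for all $i$, then $(X,x)$ is of cusp type.
\end{lemma}

\begin{proof}
The bundle $\Theta(-E-K)$ is flat, so $H^1(Y,\Theta(-E))=0$ by Lemma \ref{van}. If $E$ were irreducible, $\theta$ would extend to $Y$, contrary to Lemma \ref{noder}.

So $E$ is reducible, and we apply \eqref{degree} on the model of Lemma \ref{model}. Each component is rational. It has either two nodes and no orbifold points, or one node and two orbifold points of order two. Thus $E$ is a cycle, or a chain with two such points on each end component. In the second case, the \'etale double cover with nontrivial monodromy at the four orbifold points is a cycle of rational curves.
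\end{proof}

The next proof is a version of Camacho's argument for separatrices \cite{Cam}.

\begin{lemma}\label{irred}
If $(K+E)\cdot E_1>0$, then $E=E_1$ and the image of $\rho$ is $\OO_E\theta$.
\end{lemma}

\begin{proof}
The determinant of $\rho$ vanishes on $E_1$ for degree reasons, and hence on $E$ by Lemma \ref{max}. By Lemma \ref{anchor} the image of $\rho$ is a line subbundle $\ell\subset\Theta|_E$. It has degree zero on each component, since $\Lambda$ and $\Theta^*$ are nef.

Call $E_i$ \emph{radial} if $\ell|_{E_i}=\OO_{E_i}\theta_i$. Two radial components cannot meet. If $E_i$ is not radial, then $\ell$ maps nontrivially to the last term of \eqref{atiyah}, which has degree at most zero. So $\ell$ splits \eqref{atiyah} and $(K+E)\cdot E_i=0$, and in particular $E_i$ contains at most two nodes. Thus $E_1$ is radial. If $E\neq E_1$, the union of the non-radial components is nonempty, and any connected component $F$ of this union is a chain.

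Let $E_i\subseteq F$, and let $p\in E_i\cap E_j$ be a node with local equations $u_i,u_j$. Write
$$\ell(p)=\CC(\lambda_{i,p}u_i\partial_{u_i}+u_j\partial_{u_j}).$$
If $E_j$ is radial then $\lambda_{i,p}=0$, and otherwise $\lambda_{i,p}\lambda_{j,p}=1$. A splitting of \eqref{atiyah} is a logarithmic connection on the normal bundle of $E_i$, so the residue theorem gives
$$E_i^2=\sum_p\lambda_{i,p}(E_i\cdot E_j)_p.$$
As $F$ is a chain, we can choose nonzero complex numbers $z_i$ with $z_j=-\lambda_{i,p}z_i$ at each node of $F$. Then $\sum_{E_i\subseteq F}z_iE_i$ is orthogonal to every component of $F$. This contradicts the nondegeneracy of the intersection matrix of $F$.
\end{proof}

\subsection{The Irreducible Case}

We now assume in addition that $E$ is irreducible and $(K+E)\cdot E>0$. By Lemma \ref{irred}, the image of $\UU|_E\to\VV|_E$ is $\OO_E[\theta]$. Taking sections gives a homomorphism $D\to\CC[\theta]$.

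\begin{lemma}\label{Qexists}
Some $Q\in D$ has nonconstant image in $\CC[\theta]$.
\end{lemma}

\begin{proof}
Suppose not. The ideal $J=H^0(Y,\VV(-H-E))$ of $D$ contains a power of the kernel of $D\to\CC[\theta]$. So $D/J$ is a finitely generated $\CC$-algebra with a nilpotent ideal of codimension one. It is therefore finite dimensional.

The kernel $\mathcal K$ of the surjection $\UU^m|_E\to\bigoplus_{l\leq m}\OO_E\theta^l$ is flat. By the choice of $H$, Serre duality gives $H^1(E,\mathcal K(-H))=0$, and Lemma \ref{van} gives $H^1(Y,\UU^m(-H-E))=0$. Let $g$ be a nonzero section of $\OO(-H)|_E$. The two vanishings show that $g\theta^m$ is the image in $\VV(-H)|_E$ of an element of $H^0(Y,\UU^m(-H))$. As $m$ varies these elements are linearly independent modulo $J$, a contradiction.
\end{proof}

\begin{proposition}\label{diag}
The germ $(X,x)$ is of diagonal type.
\end{proposition}

\begin{proof}
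Return to the model of Lemma \ref{model}; this only rescales $\theta$. There $E$ is an orbifold curve of negative Euler characteristic, so it has a finite \'etale Galois cover by a smooth projective curve $C$ of genus at least two. The corresponding cover $Y'$ is a manifold. The operator $Q$ lifts to a logarithmic operator on $Y'$ whose restriction to $C$ is a nonconstant polynomial $q(\theta)$. We determine the formal neighbourhood of $C$ by Grauert's method \cite{Gra}.

Put $L=\OO(-C)|_C$, which has positive degree, and $\EE=\Theta|_C$. The logarithmic vector fields of weight $k$ on the normal bundle of $C$ form the sheaf $L^k\otimes\EE$. For $k\geq1$, let
$$\GG_k=\exp\Big(\prod_{l\geq k}L^l\otimes\EE\Big).$$
The formal neighbourhood of $C$ is obtained from that of the zero section in its normal bundle by regluing with a cocycle in $\GG_1$, on a fixed cover of $C$ by coordinate discs. The group $\GG_k/\GG_{k+1}=L^k\otimes\EE$ is central in $\GG_1/\GG_{k+1}$. So two cocycles which agree modulo $\GG_k$ have a difference class in $H^1(L^k\otimes\EE)$. If this class vanishes, a change of charts by a cochain in $\GG_k$ makes them agree modulo $\GG_{k+1}$.

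Suppose that our cocycle could be moved into $\GG_j$ for every $j$. Then $\theta$ would extend to every $jC$, and hence to $Y'$. Its average over the Galois group would contradict Lemma \ref{noder}. We may therefore assume that the cocycle lies in $\GG_j$ and that its leading term $(\alpha_{ab})$ has nonzero class $\alpha\in H^1(L^j\otimes\EE)$.

In each chart, expand $Q=q(\theta)+\sum_{k\geq1}Q_{a,k}$ by weight. Comparing terms of weight $j$ on overlaps gives, with a suitable sign convention,
\begin{equation}\label{cob}
Q_{a,j}-Q_{b,j}=[q(\theta),\alpha_{ab}]=\alpha_{ab}\big(q(\theta+j)-q(\theta)\big).
\end{equation}
Let $\VV_j$ be the sheaf on $C$ of logarithmic operators of weight $j$. Locally it is $t^j\OO_C[\partial_z,\theta]$. Choose $\lambda\neq0$ with $q(\lambda+j)\neq q(\lambda)$, and put $\WW=\VV_j/\VV_j(\theta-\lambda)$. This sheaf is filtered by the order in $\partial_z$, with $\gr^m\WW=L^j\otimes T_C^m$. Since $\lambda\neq0$, the natural map $L^j\otimes\EE\to\WW^1$ is an isomorphism.

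By \eqref{cob}, the class $\alpha$ vanishes in $H^1(\WW^m)$ for some $m$. The least such $m$ is at least $2$ and satisfies $H^0(L^j\otimes T_C^m)\neq0$. Therefore $\deg L^j\geq2\deg K_C$. For $k\geq j$ it follows that $H^1(L^k)=0$, and so
$$H^1(L^k\otimes\EE)\cong H^1(L^k\otimes T_C)\cong H^0(K_C^2\otimes L^{-k})^*.$$
As $\alpha\neq0$, we conclude that $L^j\cong K_C^2$. The displayed space thus has dimension one for $k=j$ and is zero for $k>j$. Rescaling the normal bundle multiplies $\alpha$ by an arbitrary nonzero scalar. Hence all cocycles in $\GG_j$ with nonzero leading class define isomorphic formal neighbourhoods.

It remains to exhibit one such cocycle. Near the diagonal of the symmetric square of $C$ we have coordinates $z=(z_1+z_2)/2$ and $s=(z_1-z_2)^2/4$. A change of coordinate $\phi$ on $C$ acts by
$$z\mapsto\phi(z)+\tfrac12\phi''(z)s+O(s^2),\qquad s\mapsto\phi'(z)^2s+O(s^2).$$
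The conormal bundle of the diagonal is $K_C^2\cong L^j$. Putting $s=t^j$, with the choices of roots prescribed by $L$, gives a cyclic cover $Y''$ of a neighbourhood of the diagonal, in which $C$ has conormal bundle $L$. Its cocycle lies in $\GG_j$. The leading term maps to the class of $\frac12d\log\phi'$ in $H^1(L^j\otimes T_C)=H^1(K_C)$, which is nonzero because $\deg K_C\neq0$.

So $Y'$ and $Y''$ are formally isomorphic along $C$. Their contractions have isomorphic complete local rings, and hence are isomorphic germs \cite{Artin}. Finally, $X_C$ and the contraction of $Y''$ both cover the contraction of the diagonal in the symmetric square, so they have a common cover.
\end{proof}

\subsection{Generation by a Laplacian}

We now drop the assumptions of the last two subsections.

\begin{proposition}\label{laplace}
If $(X,x)$ is of cusp or diagonal type, then $\widehat D$ is generated by some $\widehat D^m$, and $(X,x)$ is not quasi-free.
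\end{proposition}

We first carry out a computation with symbols. Given a flat extension $\Lambda$ on a nef model, put
$$S_{m,k}=H^0(Y,\Sym^m\Lambda\otimes\OO(-kE)),\qquad S_m=S_{m,0}=H^0(U,\Sym^mT_U).$$
By Proposition \ref{env}, the Poisson bracket maps $S_{m,k}\times S_{m',k'}$ to $S_{m+m'-1,k+k'}$.

We shall use the following description of cusps \cite{Hir,Lau73}. The punctured germ is the quotient of the region $\operatorname{Im}z_1\operatorname{Im}z_2\gg0$, in the product of two upper half planes, by a group $M\rtimes\langle\varepsilon\rangle$. Here $M\subset\mathbb R^2$ is a lattice in a real quadratic field, and the unit $\varepsilon>1$ acts by $(z_1,z_2)\mapsto(\varepsilon z_1,\varepsilon^{-1}z_2)$. The minimal resolution is locally toric, and its monomials are the functions $e^{2\pi i(\alpha_1z_1+\alpha_2z_2)}$ with $\alpha$ in the dual lattice $M^\vee$. Covers of cusps are cusps, and after passing to a cover the cycle has at least two components.

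\begin{lemma}\label{symbols}
Let $(X,x)$ be a cusp whose minimal cycle has at least two components, or a cover of some $X_C$. Then it has a nef model with a flat extension $\Lambda=L_1\oplus L_2$, and a nowhere vanishing section $\sigma_0$ of $L_1\otimes L_2$, such that:
\begin{enumerate}
\item every global section of $L_i^m$ vanishes on $E$, for $m\geq1$;
\item $S_{m,k}=\sigma_0S_{m-2,k}+\{\sigma_0,S_{m-1,k}\}$ for $m\geq2$ and $k\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $U$ will have distinguished local coordinates $z_1,z_2$, with $L_i|_U$ spanned by $\zeta_i=\partial/\partial z_i$ and $\sigma_0=b^{-1}\zeta_1\zeta_2$. All summands of $\Sym^m\Lambda$ other than $L_1^m$ and $L_2^m$ are divisible by $\sigma_0$. Modulo these summands, for $m\geq2$,
$$\{\sigma_0,g\zeta_1^{m-1}\}\equiv b^{-1}\frac{\partial g}{\partial z_2}\,\zeta_1^m.$$
By symmetry, (2) reduces to the following claim: given $h\zeta_1^m\in S_{m,k}$, there is $g\zeta_1^{m-1}\in S_{m-1,k}$ with $\partial g/\partial z_2=bh$.

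For a cusp, take the minimal resolution, with $\Lambda=\Theta$ and $b=1$. Locally $\zeta_1,\zeta_2$ is a frame of $\Theta$. The bundles $L_i$ are trivial on each $E_j$ and have monodromy $\varepsilon^{\pm1}$ around the cycle. This proves flatness and (1).

Expand $h=\sum c_\alpha e^{2\pi i(\alpha_1z_1+\alpha_2z_2)}$. Invariance of $h\zeta_1^m$ under $\varepsilon$ gives $c_0=0$. Define $g$ by dividing each $c_\alpha$ by $2\pi i\alpha_2$. As $|\alpha_1\alpha_2|$ is bounded away from zero on $M^\vee\setminus\{0\}$, the resulting series converges. It is the unique periodic solution with no constant term, so $g\zeta_1^{m-1}$ is invariant. The same monomials occur in $g$ and $h$, so they vanish to the same order along each $E_j$. This proves the claim.

For a cover of $X_C$, let $Y$ be the normalisation in that cover of a neighbourhood of the diagonal $\Delta\subset C\times C$. This is a nef model, with local coordinates $z_1,t$ such that $z_2-z_1=t^e$. Let $L_i$ be the pullback of $\mathrm{pr}_i^*T_C(-\Delta)$, which is trivial on $E$. There is a bidifferential $b\,dz_1dz_2$ on $C\times C$ with a double pole along $\Delta$ and leading term $(z_2-z_1)^{-2}dz_1dz_2$ \cite[Chapter II]{Fay}. Its inverse is our $\sigma_0$.

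The expression $bh\,dz_2\otimes\zeta_1^{m-1}$ is a well defined relative form along the fibres of the first projection, with values in $\mathrm{pr}_1^*T_C^{m-1}$. Since $h=O(t^{em+k})$, we have $bh\,dz_2=O(t^{e(m-1)+k-1})\,dt$ on each fibre. Integrating from $t=0$ gives $g=O(t^{e(m-1)+k})$, which proves the claim.

If (1) failed, taking a norm would give a nowhere vanishing section of some positive power $L_1^r$ near $\Delta$, up to symmetry. After scaling, it would have the local form
$$(z_2-z_1)^r\big(1+\gamma(z_1)(z_2-z_1)+\cdots\big)\zeta_1^r.$$
Under a change of coordinate $\phi$, the form $\gamma\,dz$ changes by $\pm\frac r2d\log\phi'$. Thus $d\log\phi'$ would be a coboundary, contrary to $\deg K_C\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{laplace}]
Choose a Galois cover $(X',x')$, with group $G$, to which Lemma \ref{symbols} applies. We use the notation of that lemma on $X'$.

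If $(X,x)$ were quasi-free, we could choose $X'$ with free tangent sheaf. By Lemma \ref{max}, a basis and its dual basis would extend to sections of $\Lambda$ and $\Lambda^*$, and so would trivialise $\Lambda$. This contradicts Lemma \ref{symbols}(1).

The group $G$ acts on $S=\bigoplus S_m$, but it need not preserve the splitting of $\Lambda$. However, by Lemma \ref{van}(2), an element of $S_2$ lies in $S_{2,1}$ exactly when one of its powers lies in $\mm'S$. So $S_{2,1}$ is $G$-stable. By Lemma \ref{symbols}(1), the quotient $S_2/S_{2,1}$ is spanned by $\sigma_0$. Averaging therefore gives $\sigma\in\sigma_0+S_{2,1}$ on which $G$ acts by a character. For $m\geq2$, Lemma \ref{symbols}(2) yields
$$S_{m,k}=\sigma S_{m-2,k}+\{\sigma,S_{m-1,k}\}+S_{m,k+1}.$$
The submodules $S_{m,k}$ define the $\mm'$-adic topology of $S_m$. By successive approximation,
\begin{equation}\label{gen}
\widehat S_m=\sigma\widehat S_{m-2}+\{\sigma,\widehat S_{m-1}\}\qquad(m\geq2).
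\end{equation}

The tensor $\sigma$ is nondegenerate near $E$, so it defines a holomorphic Riemannian metric on $U'$. Let $\nabla$ be its Levi-Civita connection. For $s\in S_m$, the operator $g\mapsto\langle s,\nabla^mg\rangle$ has symbol $s$, so $\gr D'=S$. Let $Q$ be the operator obtained from $s=\sigma$, that is, the Laplacian. Then $G$ acts on $Q$ by a character.

By \eqref{gen}, an operator of order $m\geq2$ in $\widehat D'$ agrees up to lower order terms with $QP_1+[Q,P_2]$, where $P_1$ and $P_2$ have order less than $m$. By induction, $\widehat D'$ is generated as a $\CC[Q]$-bimodule by the operators of order at most one. Put $d=|G|$, so that $Q^d\in D$. Then $\widehat D'$ is generated as a $\CC[Q^d]$-bimodule by the operators of order at most $4d$. Averaging over $G$ is a map of $\CC[Q^d]$-bimodules and does not increase order. Hence $\widehat D$ is generated by $\widehat D^{4d}$.
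\end{proof}

\begin{proof}[Proof of Theorem \ref{fg}]
By Lemma \ref{local} we may consider one singularity at a time. If it is quasi-free, then $\gr D$ is finitely generated over $R$, as in the proof of Theorem \ref{noeth}. Proposition \ref{laplace} deals with the other two types and gives the last assertion of the theorem. Conversely, suppose that $D$ is generated by some $D^m$ and that the singularity is not quasi-free. By Lemmas \ref{cusp} and \ref{irred} and Proposition \ref{diag}, it is of cusp or diagonal type.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lc}]
Both classes of singularities are closed under covers. A germ with free tangent sheaf is smooth if it is quasi-homogeneous \cite{Hoc} or log canonical \cite{Dru,GK}. So in these classes the quasi-free germs are the quotient singularities.

It remains to exclude the diagonal type. Such a germ is not log canonical, because one of its covers has an exceptional curve of genus at least two. Nor is it quasi-homogeneous. Indeed, Lemma \ref{noder} applies to it by Proposition \ref{laplace}, so its derivations act topologically nilpotently on $R$, which an Euler derivation does not.
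\end{proof}

\section{When the Idealizer is Noetherian}

For an $\OO(X)$-module $M$, let $\DD(X,M)$ be the right $\DD(X)$-module of differential operators $\OO(X)\to M$. The following is the easy direction of the usual criterion for noetherian idealizers; compare \cite[Proposition 2.1]{Rog}.

\begin{lemma}\label{crit}
Let $X\subsetneq\mathbb A^n$ have ideal $I$, and suppose that $\II=\II_{A_n}(IA_n)$ is right noetherian. Then $\DD(X,M)$ is a noetherian $\DD(X)$-module for every finitely generated $\OO(X)$-module $M$.
\end{lemma}

\begin{proof}
For $0\neq f\in I$ we have $A_n\cong fA_n\subseteq\II$ as right $\II$-modules. So every finitely generated right $A_n$-module is noetherian over $\II$. This applies to $M\otimes_{\OO(\mathbb A^n)}A_n$, the module of differential operators $\OO(\mathbb A^n)\to M$. The operators which kill $I$ form its $\II$-submodule $\DD(X,M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ideal}]
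Suppose that the idealizer is right noetherian and that $x$ is a singular point of the normalisation $\NX$. Let $R$ and $D$ refer to the germ $(\NX,x)$. Choose $0\neq c\in\OO(X)$ with $c\,\OO(\NX)\subseteq\OO(X)$. Then $P\circ c\in D$ for every $P\in\DD(X)$.

Suppose first that $x$ is not a quotient singularity, and take a nef model $Y$. The dual of $\VV^m$ is nef, so $D=H^0(Y,\VV)$ by Lemma \ref{max}. Hence $D$ preserves the ideals $\mathfrak a_k=H^0(Y,\OO(-kE))$ of $R$. Let $\mathfrak b_k$ be the $\DD(X)$-submodule of $\OO(X)$ generated by $c(\mathfrak a_k\cap\OO(\NX))$. The $\mathfrak b_k$ form a descending chain of nonzero ideals, with $\mathfrak b_k\subseteq\mathfrak a_k$. Their localisations at the image $y\in X$ of $x$ have zero intersection, so they do not stabilise.

If $M$ is the residue field at $y$, then $\DD(X,M)$ consists of the linear functionals which kill a power of the maximal ideal of $y$. The annihilators of the $\mathfrak b_k$ in this module form an ascending chain of submodules which does not stabilise. This contradicts Lemma \ref{crit}.

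Suppose next that $(\NX,x)=\CC^2/G$, where $G\neq1$ acts freely away from the origin. The exceptional divisor of a resolution is simply connected, so the meridians of its components normally generate $G$. Choose a component with nontrivial meridian, and an algebraic curve crossing it transversally at a general point. Let $Z$ be the normalisation of the image of this curve in $\NX$. We obtain a finite map $\gamma\colon Z\to X$ with $\gamma^*c\neq0$, and a point $z\in Z$ above $x$ at which the curve germ does not lift to $\CC^2$.

Choose a vector field $\delta$ on $Z$ which is nonzero at $z$, and an analytic coordinate $s$ at $z$ with $\delta=d/ds$. Along a multivalued lift of the germ, some linear coordinate $u$ of $\CC^2$ becomes a Puiseux series in $s$ with a non-integral exponent. The same is then true of $cu$.

The operators $\delta^m\circ\gamma^*$ lie in $\DD(X,\OO(Z))$. By Lemma \ref{crit} there is an integer $m_0$ such that, for every $m$,
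$$\delta^m\circ\gamma^*=\sum_{i\leq m_0}\delta^i\circ\gamma^*\circ P_{im}\qquad\text{with }P_{im}\in\DD(X).$$
These identities hold for holomorphic functions near a general point of $\gamma(Z)$, so we may apply them to $cu$. Each $P_{im}\circ c$ lifts to a holomorphic operator on $(\CC^2,0)$. Hence the right side gives a Puiseux series of order at least $-m_0$. The order of $\delta^m\gamma^*(cu)$ tends to $-\infty$, because of the non-integral exponent. This contradiction shows that $\NX$ is smooth.

Finally, the ring $\II_{A_3}(fA_3)=A_3\cap fA_3f^{-1}$ has the anti-automorphism $P\mapsto fP^{t}f^{-1}$, where $P^t$ is the formal adjoint. So it is left noetherian if and only if it is right noetherian; compare \cite{Rey}. It is right noetherian for smooth $\mathbb V(f)$ by McCaffrey's theorem \cite{McC}, and the last assertion follows.
\end{proof}

\end{document}
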